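\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{cite}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy
\title{Cancellation of Bernoulli factors in Kakutani equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Kakutani equivalence of products $T\times B$, where $B$ is a Bernoulli shift of finite entropy. We prove that if $T$ and $S$ are ergodic, aperiodic and of the same finite entropy, and $T\times B$ is equivalent to $S\times B$, then $T$ is equivalent to $S$. On the other hand, cancellation may fail when the two entropies are positive and different. This settles a question of Ornstein, Rudolph and Weiss from 1982. The main case, that of zero entropy, follows from a characterization of Kakutani equivalence through the flip on relatively independent squares. Finally, we construct an automorphism of finite entropy which is not equivalent to any product of a zero entropy automorphism and a Bernoulli shift.
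\end{abstract}

\section{Introduction}

Kakutani equivalence, which identifies two ergodic automorphisms when they induce isomorphic automorphisms on some sets of positive measure, was introduced in \cite{Kak} in 1943. Its theory was developed by Feldman \cite{Fe}, Katok \cite{Kat} and Ornstein, Rudolph and Weiss \cite{ORW}, in close analogy with the isomorphism theory of Bernoulli shifts. For either relation, one may ask what is lost when an ergodic automorphism is multiplied by a Bernoulli shift $B$ of finite entropy. For isomorphism, nothing is lost:
\begin{enumerate}
\item[(i)] if $T$ and $S$ have zero entropy and $T\times B\cong S\times B$, then $T\cong S$, since these are the Pinsker factors of the two products;
\item[(ii)] the same holds for all $T$ and $S$ of finite entropy (\cite[Proposition~2]{Th2}, together with \cite{Au}).
\end{enumerate}
The argument behind (i) is not available for Kakutani equivalence, because inducing does not respect the Pinsker factor. For instance, the product of an irrational rotation and $B$ is equivalent to $B$, see \cite{ORW}. The question whether there are inequivalent $T$ and $S$ for which $T\times B$ and $S\times B$ are equivalent goes back to \cite[p.~101]{ORW}. In 2025 it was listed as open by Gerber and Kunde \cite{GK}, who obtained cancellation results for special families of automorphisms. They also present an example of Lema\'nczyk in which an irrational rotation cannot be cancelled from an isomorphism.

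The question has a cheap answer if exactly one of $T$, $S$ has zero entropy: take an irrational rotation and $B$ itself. Its substance lies in the case of equal entropies, which is the situation of (i) and (ii). Our main result settles this case.\footnote{Aperiodicity cannot be dropped, as the one-point system and an irrational rotation show.}

\begin{theorem}\label{t:main}
Let $T$ and $S$ be ergodic aperiodic automorphisms with $h(T)=h(S)<\infty$, and let $B$ be a Bernoulli shift with $0<h(B)<\infty$. If $T\times B$ and $S\times B$ are Kakutani equivalent, then $T$ and $S$ are Kakutani equivalent, and even evenly so.
\end{theorem}

In positive entropy, Theorem~\ref{t:main} follows from the same ingredients as (ii). The difficulty is in zero entropy. The sets on which we induce depend on the Bernoulli coordinate and in general carry positive entropy, so the given equivalence does not restrict to $T$ and $S$. A new one has to be built.

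Our construction resembles a device of Berk, G\'orska and de la Rue \cite{BGR}. To prove that every multiplier of the class of systems disjoint from all ergodic ones is an identity, they pass to the relatively independent square over the space of ergodic components and twist it by the flip of the two coordinates. Comparing the twisted system with the original one then rules out non-trivial weakly mixing fibers. Our argument runs in the opposite direction. If the flip moves names only by a small $\bar f$-distance, then twisting by it along a Rokhlin tower amounts to a change of time, and such twists make the fibers trivial. In Section~\ref{s:flip} this leads to a characterization of Kakutani equivalence (Theorem~\ref{t:crit}). We pass to the limit by the Baire category method of Burton and Rothstein \cite{BR}, see also \cite{KR}. In Section~\ref{s:cancel} we check the criterion by concentration of measure and prove Theorem~\ref{t:main}.

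Sections~\ref{s:J} and~\ref{s:U} contain two examples.

\begin{theorem}\label{t:ex}
\begin{enumerate}[(a)]
\item For every Bernoulli shift $B$ with $0<h(B)<\infty$, there are ergodic $T$ and $S$ with $0<h(T)<h(S)<\infty$ such that $T\times B$ and $S\times B$ are Kakutani equivalent, while $T$ and $S$ are not.
\item There is an ergodic automorphism $U$ with $0<h(U)<\infty$ which is not Kakutani equivalent to the product of a zero entropy automorphism and a Bernoulli shift.
\end{enumerate}
\end{theorem}

Part (a) completes the answer to the question. Part (b), for which we know no earlier reference, shows that a decomposition into a zero entropy part and a Bernoulli part need not exist up to Kakutani equivalence. When it exists, its aperiodic zero entropy part is unique up to equivalence (Proposition~\ref{p:zero}).

\section{Preliminaries}

\subsection{Kakutani equivalence}

All automorphisms act on standard Borel probability spaces and are assumed to be ergodic. By $T_A$ we denote the automorphism induced by $T$ on $A$. A \emph{Bernoulli shift} is the shift on $(K^{\z},\kappa^{\otimes\z})$, where $(K,\kappa)$ is any standard probability space. Unless we say otherwise, its entropy may be zero or infinite.

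Given $(X,\mu,T)$, $(Y,\nu,S)$ and $\beta>0$, we write $T\sim_\beta S$ if $T_A\cong S_{A'}$ for some sets with $\mu(A)=\beta\nu(A')>0$. Kakutani equivalence means that this holds for some $\beta$, and \emph{even} equivalence is the case $\beta=1$. We recall the standard rules (see \cite{ORW}). We have $T\sim_{\mu(A)}T_A$. If $T\sim_\beta S$ and $S\sim_{\beta'}R$, then $S\sim_{1/\beta}T$ and $T\sim_{\beta\beta'}R$. By Abramov's formula, $T\sim_\beta S$ implies $h(T)=\beta h(S)$.

\begin{lemma}\label{l:tower}
We have $T\sim_\beta S$ if and only if there are an ergodic system $(W,m,V)$ and a partition $W=C\cup C'$ such that $V_C\cong T$, $V_{C'}\cong S$ and $m(C')=\beta m(C)$.
\end{lemma}
\begin{proof}
Identify $T_A$ with $S_{A'}$ and let $r$, $r'$ be the two return times. Let $V$ be the tower of height $r+r'$ over $T_A$, and let $C$ consist of the lowest $r$ levels. By Kac's formula, $m(C')/m(C)=\mu(A)/\nu(A')$. The converse follows from the rules above.
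\end{proof}

\subsection{Words}\label{ss:words}

Let $\Gamma^*$ be the set of finite words over a finite alphabet $\Gamma$, including the empty word. Let $\ell(u,u')$ be the length of a longest common subsequence of $u$ and $u'$, and set
\[
d(u,u'):=|u|+|u'|-2\ell(u,u').
\]
This is the least number of deletions and insertions turning $u$ into $u'$, so it is a metric. On words of length $n$, $d/2n$ is the $\bar f$-metric. For an automorphism $T$ and a map $\phi:X\to\Gamma^*$, we denote by $\phi^{(n)}(z)$ the concatenation $\phi(z)\phi(Tz)\cdots\phi(T^{n-1}z)$. We will use three elementary facts.
\begin{enumerate}
\item[(W1)] We have $d(u_1u_2,u_1'u_2')\le d(u_1,u_1')+d(u_2,u_2')$.
\item[(W2)] If $u'=u_0'\cdots u_{n-1}'$, then every word $u$ can be cut as $u=u_0\cdots u_{n-1}$ with $\sum_jd(u_j,u_j')=d(u,u')$. Indeed, fix a longest common subsequence and cut $u$ so that matched letters get the same index.
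\item[(W3)] Let $|\phi|$ be integrable and let the $\sigma$-algebras $\mathcal F_k$ increase to the whole $\sigma$-algebra. For every $\ep>0$ there are $k$ and an $\mathcal F_k$-measurable $\psi$ with finitely many values such that $\int d(\phi,\psi)<\ep$. To see this, replace the long values of $\phi$ by the empty word and approximate the remaining level sets.
\end{enumerate}

Assume now that $T\sim_\beta S$ and that $\gamma:Y\to\Gamma$ is measurable. Take $V$ from Lemma~\ref{l:tower} and identify $C$ with $X$ and $C'$ with $Y$. For $z\in X$, let $\phi(z)$ be the word of the values of $\gamma$ read along the $V$-orbit of $z$ before its return to $C$. Let $\pi(z)$ be the first point of $C'$ on the forward orbit of $z$. Then $\phi^{(n)}(z)$ is an initial segment of the $\gamma$-name of $\pi(z)$ under $S$. By Kac's formula and the ergodic theorem,
\begin{equation}\label{e:length}
\int|\phi|\,d\mu=\beta\qquad\text{and}\qquad |\phi^{(n)}|/n\to\beta\ \text{ in }L^1.
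\end{equation}
Since $\pi^{-1}E\subset\bigcup_jV^{-j}E$, the measure $\pi_*\mu$ is absolutely continuous with respect to $\nu$. Hence
\begin{equation}\label{e:ac}
\nu(E_n)\to0\quad\Longrightarrow\quad\mu(\pi^{-1}E_n)\to0.
\end{equation}
We call $(\phi,\pi)$ the \emph{coding} given by the equivalence and by $\gamma$.

\subsection{Shuffles}

Let $T$ and $S$ have finite entropy. By Krieger's theorem, we may regard them as the shifts on $(\Sigma^\z,\mu)$ and $(\Gamma^\z,\nu)$, where $\Sigma$ and $\Gamma$ are disjoint finite alphabets. A \emph{shuffle} of $T$ and $S$ with ratio $\beta$ is an ergodic shift-invariant measure $\rho$ on $(\Sigma\cup\Gamma)^\z$ such that:
\begin{enumerate}
\item $\rho(w_0\in\Gamma)=\beta\rho(w_0\in\Sigma)$;
\item given $w_0\in\Sigma$, the subsequence of $\Sigma$-letters of $w$ has law $\mu$;
\item given $w_0\in\Gamma$, the subsequence of $\Gamma$-letters of $w$ has law $\nu$.
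\end{enumerate}
Shuffles will play the role of joinings. We denote the set of them by $Sh_\beta(T,S)$ and give it the weak$^*$ topology.

Under $\PP:=\rho(\,\cdot\mid w_0\in\Sigma)$, we write
\[
w=\cdots x_{-1}v_{-1}\,x_0v_0\,x_1v_1\cdots,\qquad x_i\in\Sigma,\quad v_i\in\Gamma^*,\quad x_0=w_0,
\]
and we set $x^{(n)}:=x_0\cdots x_{n-1}$ and $v^{(n)}:=v_0\cdots v_{n-1}$. The process $(x_i,v_i)_{i\in\z}$ is stationary and ergodic, with $\E|v_0|=\beta$. It represents the automorphism induced by the shift on $\{w_0\in\Sigma\}$. Conversely, every such process comes from a unique ergodic measure satisfying condition~1, by the tower construction.

\begin{lemma}\label{l:polish}
The space $Sh_\beta(T,S)$ is Polish. A sequence converges in it if and only if the finite-dimensional distributions of $(x_i,v_i)$ converge to those of the limit.
\end{lemma}
\begin{proof}
For $a\in\Sigma^n$, let $E_a$ be the open set where $w_0\in\Sigma$ and the first $n$ $\Sigma$-letters, counted from position $0$, spell $a$. By recurrence, $\sum_a\rho(E_a)=\rho(w_0\in\Sigma)$ for every invariant $\rho$. So, given condition~1, condition~2 is equivalent to the inequalities $\rho(E_a)\le\mu[a]/(1+\beta)$, which are closed conditions. The same applies to condition~3. As the ergodic measures form a $G_\delta$ set, the first claim follows.

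An event $\{(x_i,v_i)=(a_i,c_i),\ 0\le i<k\}$ is a finite union of cylinders, which gives one implication. Conversely, the $\rho$-measure of a cylinder is a countable sum of $\rho$-measures of such events. By Fatou's lemma it is lower semicontinuous with respect to the finite-dimensional distributions. The measures of the cylinders of a given length add up to $1$, so each of them is continuous.
\end{proof}

\subsection{The relatively independent square and the flip}

Fix $\rho\in Sh_\beta(T,S)$ and $n\ge1$. We form the relatively independent square over $x^{(n)}$. That is, we let $(\tilde v_0,\dots,\tilde v_{n-1})$ be a copy of $(v_0,\dots,v_{n-1})$ which, given $x^{(n)}$, has the same law and is independent of it. The \emph{flip} exchanges the two copies, and its mean displacement is
\[
D_n(\rho):=\E\,d(v^{(n)},\tilde v^{(n)}).
\]
We say that the flip over $\Sigma$ is \emph{loosely trivial} if $D_n(\rho)/n\to0$. We also set
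\[
\theta_\Sigma(\rho):=\inf_{n,F}\frac1n\E\,d\big(F(x^{(n)}),v^{(n)}\big),\qquad
\eta_\Sigma(\rho):=\inf_{k,G}\PP\big(v_0\ne G(x_{-k},\dots,x_k)\big),
\]
where $F$ and $G$ range over all maps with values in $\Gamma^*$. Exchanging the roles of the two alphabets, we define the flip over $\Gamma$ and the numbers $\theta_\Gamma(\rho)$, $\eta_\Gamma(\rho)$.

\begin{lemma}\label{l:theta}
\begin{enumerate}[(a)]
\item We have $\theta_\Sigma(\rho)=\lim_n\frac1n\inf_F\E\,d(F(x^{(n)}),v^{(n)})$. This number vanishes if and only if the flip over $\Sigma$ is loosely trivial.
\item We have $\eta_\Sigma(\rho)=0$ if and only if $v_0$ is a measurable function of $x$. In this case $\theta_\Sigma(\rho)=0$, and the automorphism induced on $\{w_0\in\Sigma\}$ is isomorphic to $T$.
\item The functions $\theta_\Sigma$ and $\eta_\Sigma$ are upper semicontinuous on $Sh_\beta(T,S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
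(a) Let $I_n:=\inf_F\E\,d(F(x^{(n)}),v^{(n)})$. This sequence is subadditive by (W1), which gives the limit. The triangle inequality yields $D_n\le2I_n$. Choosing for each value of $x^{(n)}$ a best value of $\tilde v^{(n)}$ yields $I_n\le D_n$.

(b) The equivalence and the isomorphism are clear. If $v_0=\phi(x)$, take from (W3) a map $\psi$ depending on $x_{-k},\dots,x_k$. The concatenation of $\psi(T^ix)$ over $k\le i<n-k$ is a function of $x^{(n)}$, and its mean distance to $v^{(n)}$ is at most $\ep n+2k\beta$.

(c) For fixed $n$ and $F$ we have
\[
\E\,d\big(F(x^{(n)}),v^{(n)}\big)=\E|F(x^{(n)})|+\beta n-2\,\E\,\ell\big(F(x^{(n)}),v^{(n)}\big).
\]
The first two terms do not depend on $\rho$. The last expectation is lower semicontinuous, by Lemma~\ref{l:polish} and Fatou's lemma, and so is $\PP(v_0=G(x_{-k},\dots,x_k))$. An infimum of upper semicontinuous functions is upper semicontinuous.
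\end{proof}

\subsection{Elements of the theory of Bernoulli shifts}

We need the strong form of Rokhlin's lemma (see \cite{Sh}): an aperiodic automorphism has towers of any height and of measure arbitrarily close to $1$, with base independent of a given finite partition. We also need the bounded differences inequality \cite{McD}. If $f$ is a function of $n$ independent variables, and changing one variable changes $f$ by at most $L$, then
\begin{equation}\label{e:mcd}
\PP(\E f-f\ge\ep n)\le\exp(-2\ep^2n/L^2).
\end{equation}
The next three results are used only for the positive entropy case of Theorem~\ref{t:main}.

\begin{theorem}\label{t:cited}
Let all the automorphisms below have finite entropy.
\begin{enumerate}[(a)]
\item {\rm(Ornstein \cite{Or})} Bernoulli shifts of equal entropy are isomorphic.
\item {\rm(Thouvenot \cite{Th1})} If $B$ is a Bernoulli shift, then every factor of $R\times B$ which contains the first coordinate is isomorphic to the product of $R$ and a Bernoulli shift.
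\item {\rm(Austin \cite{Au})} For every $\ep>0$, every automorphism is isomorphic to the product of an automorphism of entropy less than $\ep$ and a Bernoulli shift.
\end{enumerate}
\end{theorem}

\section{Loosely trivial flips yield Kakutani equivalence}\label{s:flip}

In this section $T$ and $S$ have finite entropy. We first twist a shuffle by the flip. The point is that no letter has to be altered: it is enough to change the way in which the two sequences are interleaved.

\begin{lemma}\label{l:twist}
Assume that $T$ is aperiodic, $\rho\in Sh_\beta(T,S)$ and $\theta_\Sigma(\rho)=0$. Then every neighbourhood of $\rho$ contains shuffles $\rho^*$ with $\eta_\Sigma(\rho^*)$ arbitrarily small, $\theta_\Sigma(\rho^*)=0$ and $\theta_\Gamma(\rho^*)=\theta_\Gamma(\rho)$.
\end{lemma}
\begin{proof}
Fix $k\ge1$ and $\ep>0$, and let $\rho_k$ be the law of $(x_i,v_i)_{0\le i<k}$.

\smallskip\noindent\textbf{Step 1: Freezing the flipped copy.}
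For $a\in\Sigma^n$ and $c\in(\Gamma^*)^n$, let $\Delta(a,c)\in[0,1]$ be the total variation distance between $\rho_k$ and the empirical distribution of the $k$-blocks of $(a_i,c_i)_{0\le i<n}$. The flip preserves the measure, so the ergodic theorem applies to the copy $\tilde v$ as well. Together with Lemma~\ref{l:theta}(a), it gives $n>k/\ep$ such that
\[
\E\Big[\Delta\big(x^{(n)},(\tilde v_0,\dots,\tilde v_{n-1})\big)+\tfrac1n\,d(v^{(n)},\tilde v^{(n)})\Big]<\ep.
\]
The two copies are independent given $x^{(n)}$. We can therefore choose for every $a\in\Sigma^n$ a value $c(a)=(c_0(a),\dots,c_{n-1}(a))$ of the second copy so that the function
\[
g:=\Delta\big(x^{(n)},c(x^{(n)})\big)+\min\Big\{1,\tfrac1n\,d\big(v^{(n)},c_0(x^{(n)})\cdots c_{n-1}(x^{(n)})\big)\Big\}
\]
satisfies $\E g<\ep$. Take a finite partition of $\Sigma^\z$ on whose atoms the bounded function $\E(g\mid x)$ oscillates by less than $\ep$. Let $D,TD,\dots,T^{n-1}D$ be a Rokhlin tower of measure greater than $1-\ep$, with base independent of this partition. Then
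\begin{equation}\label{e:base}
\E(g\mid x\in D)<2\ep.
\end{equation}

Whenever $T^ix\in D$, we call $[i,i+n)$ a \emph{passage} and set
\[
v^\circ_{i+j}:=c_j(x_i\cdots x_{i+n-1}),\qquad 0\le j<n.
\]
Outside the passages, let $v_i^\circ$ be empty. The process $v^\circ$ is a stationary function of $x$. With probability at least $1-2\ep$, the interval $[0,k)$ lies in a passage. Hence, by \eqref{e:base}, the law of $(x_i,v_i^\circ)_{0\le i<k}$ is within $4\ep$ of $\rho_k$ in total variation.

\smallskip\noindent\textbf{Step 2: The twist.}
The process $(x,v^\circ)$ need not define a shuffle, since its $\Gamma$-letters need not have law $\nu$. So we keep the original letters and only redistribute them. On each passage we use (W2), with a fixed rule for the choice, to cut the word $v_i\cdots v_{i+n-1}$ anew as $v_i^*\cdots v^*_{i+n-1}$, in such a way that
\[
\sum_{j=0}^{n-1}d(v^*_{i+j},v^\circ_{i+j})=d(v_i\cdots v_{i+n-1},\,v^\circ_i\cdots v^\circ_{i+n-1}).
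\]
Outside the passages we set $v_i^*:=v_i$. Distinct words are at distance at least $1$, so \eqref{e:base} yields
\begin{equation}\label{e:close}
\PP(v_0^*\ne v_0^\circ)\le3\ep.
\end{equation}
The process $(x,v^*)$ is a factor of $(x,v)$, hence it is stationary and ergodic. The total length on each passage is unchanged, so $\E|v_0^*|=\beta$. Let $\rho^*$ be the corresponding ergodic measure on $(\Sigma\cup\Gamma)^\z$. It satisfies conditions 1 and~2 in the definition of a shuffle. By \eqref{e:close}, we have $\eta_\Sigma(\rho^*)\le3\ep$, and the law of $(x_i,v_i^*)_{0\le i<k}$ is within $(3k+4)\ep$ of $\rho_k$.

\smallskip\noindent\textbf{Step 3: What the twist preserves.}
The words $v^*_0\cdots v^*_{m-1}$ and $v_0\cdots v_{m-1}$ differ only by letters added or removed at the two ends. The mean number of these letters is at most $4n\beta$, for every $m$. By Lemma~\ref{l:theta}(a), $\theta_\Sigma(\rho^*)=\theta_\Sigma(\rho)=0$.

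Now let $w$ have the law $\rho(\,\cdot\mid w_0\in\Gamma)$. Let $w^*$ be the twisted sequence, with origin at the $\Gamma$-letter which was at the origin of $w$. The map $w\mapsto w^*$ commutes with the shift to the next $\Gamma$-letter, so the law of $w^*$ is invariant and ergodic under that shift. Almost surely, $w^*$ has the word frequencies given by $\rho^*$. By the ergodic theorem, its law is $\rho^*(\,\cdot\mid w_0\in\Gamma)$.

The sequences $w$ and $w^*$ have the same subsequence of $\Gamma$-letters, which proves condition~3. Moreover, the word of $\Sigma$-letters lying between the $0$-th and the $m$-th $\Gamma$-letter changes by at most $n$ letters at each end. Hence $\theta_\Gamma(\rho^*)=\theta_\Gamma(\rho)$. Since $k$ and then $\ep$ were arbitrary, the result follows from Lemma~\ref{l:polish}.
\end{proof}

\begin{theorem}\label{t:crit}
Let $T$ and $S$ have finite entropy and let $T$ be aperiodic.
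\begin{enumerate}[(a)]
\item If the flip over $\Sigma$ is loosely trivial for some $\rho\in Sh_\beta(T,S)$, then $S$ is a factor of an automorphism $S'$ with $T\sim_\beta S'$.
\item If $S$ is aperiodic too, then $T\sim_\beta S$ if and only if both flips are loosely trivial for some $\rho\in Sh_\beta(T,S)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) By Lemma~\ref{l:theta}, the set $\mathcal K:=\{\theta_\Sigma=0\}$ is a non-empty $G_\delta$ subset of $Sh_\beta(T,S)$, hence a Polish space. Each set $\{\eta_\Sigma<1/j\}$ is open, and it is dense in $\mathcal K$ by Lemma~\ref{l:twist}. By Baire's theorem, there is a shuffle with $\eta_\Sigma=0$. For this shuffle the shift induces $T$ on $\{w_0\in\Sigma\}$, and on $\{w_0\in\Gamma\}$ it induces an extension $S'$ of $S$. It remains to use Lemma~\ref{l:tower}.

(b) Assume that $\mathcal K':=\{\theta_\Sigma=\theta_\Gamma=0\}$ is non-empty. The twist of Lemma~\ref{l:twist} does not lead out of $\mathcal K'$, and neither does the twist with the two alphabets exchanged. So all the sets $\{\eta_\Sigma<1/j\}$ and $\{\eta_\Gamma<1/j\}$ are open and dense in the Polish space $\mathcal K'$. For a shuffle in their intersection, the shift induces $T$ on $\{w_0\in\Sigma\}$ and $S$ on $\{w_0\in\Gamma\}$. Hence $T\sim_\beta S$.

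Conversely, take $V$ from Lemma~\ref{l:tower}. Read the generator of $T$ on $C$ and the generator of $S$ on $C'$. This gives a shuffle with $\eta_\Sigma=\eta_\Gamma=0$, and Lemma~\ref{l:theta} applies.
\end{proof}

\begin{remark}
If $T$ and $S$ are loosely Bernoulli of zero entropy, then constant maps $F$ show that both flips are loosely trivial for every shuffle. So Theorem~\ref{t:crit} extends the classical equivalence theorem for this class \cite{Kat,ORW}. One may also compare it with the use of an approximately inner flip in the classification of injective factors \cite{Co}.
\end{remark}

\section{Bernoulli factors can be cancelled}\label{s:cancel}

The next lemma says that information of small entropy about a coding of $T\times B$ is, up to a small distance, insensitive to the flip of two independent Bernoulli coordinates. It is a variant of the blowing-up property of Bernoulli shifts, see \cite{MS}. For a non-empty set of words $N$, we write $d(u,N):=\min_{u'\in N}d(u,u')$.

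\begin{lemma}\label{l:conc}
Let $T$ be the shift on $(\Sigma^\z,\mu)$ and let $B$ be a Bernoulli shift on $\Omega$. Let $\phi:\Sigma^\z\times\Omega\to\Gamma^*$ have integrable length, and compute $\phi^{(n)}$ along $T\times B$. For every $\ep>0$ there is $c>0$ with the following property.

Let $N_n=N_n(x,\omega)$ be random sets of words, each with countably many possible values, such that $\phi^{(n)}\in N_n$. Assume that, with probability tending to $1$, $N_n$ belongs to a deterministic family $\mathcal N_n$ of at most $e^{cn}$ sets. Then there are maps $F_n:\Sigma^n\to\Gamma^*$ such that
\[
\E\,d\big(F_n(x^{(n)}),N_n\big)\le2\ep n+o(n).
\]
\end{lemma}
\begin{proof}
By (W3), choose $\psi$ with $\E\,d(\phi,\psi)<\ep$ which depends only on the coordinates $-k,\dots,k$ of $x$ and $\omega$, and whose values have length at most $l\ge1$. Let $\psi_n(x,\omega)$ be the concatenation of the words $\psi(T^ix,B^i\omega)$ over $k\le i<n-k$. It depends only on $x^{(n)}$ and $\omega_0,\dots,\omega_{n-1}$, and by (W1),
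\begin{equation}\label{e:psi}
\E\,d(\psi_n,\phi^{(n)})\le\ep n+O(1).
\end{equation}
Changing one coordinate of $\omega$ moves $\psi_n$ by at most $L:=2l(2k+1)$. We set $c:=\ep^2/L^2$.

For a non-empty set of words $N$, let
\[
M(x,N):=\int_\Omega d\big(\psi_n(x,\tilde\omega),N\big)\,d\tilde\omega .
\]
Fix $x$ and $N$. By \eqref{e:mcd}, the inequality $M(x,N)\le d(\psi_n(x,\omega),N)+\ep n$ fails for a set of $\omega$ of measure at most $e^{-2cn}$. So, with probability at least $1-e^{-cn}$, it holds for all $N\in\mathcal N_n$ at once. Since $\phi^{(n)}\in N_n$, we obtain, with probability tending to $1$,
\[
M(x,N_n)\le d(\psi_n,\phi^{(n)})+\ep n.
\]
We always have $M(x,N_n)\le ln+|\phi^{(n)}|$, and the functions $|\phi^{(n)}|/n$ are uniformly integrable. So the exceptional set contributes $o(n)$ to the mean, and \eqref{e:psi} gives
\[
\iiint d\big(\psi_n(x,\tilde\omega),N_n(x,\omega)\big)\,d\mu(x)\,d\omega\,d\tilde\omega\le2\ep n+o(n).
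\]
It remains to fix a suitable $\tilde\omega$ and to set $F_n(x^{(n)}):=\psi_n(x,\tilde\omega)$.
\end{proof}

Let $T$ and $S$ have finite entropy. Assume that $T\times B\sim_\beta R$ and that $S$ is a factor of $R$. Take $V$ from Lemma~\ref{l:tower}, and read the generator of $T$ on $C$ and the generator of $S$ on $C'$. This defines an element of $Sh_\beta(T,S)$, which we call the \emph{associated shuffle}.

\begin{lemma}\label{l:assoc}
If $h(S)=0$, then the associated shuffle satisfies $\theta_\Sigma=0$.
\end{lemma}
\begin{proof}
Let $(\phi,\pi)$ be the coding given by the equivalence $T\times B\sim_\beta R$ and by the generator of $S$. Then $v^{(n)}=\phi^{(n)}$. Since $h(S)=0$, there is a set of $e^{o(n)}$ names of length $\lceil2\beta n\rceil$ whose measure tends to $1$. By \eqref{e:length} and \eqref{e:ac}, with probability tending to $1$, the word $\phi^{(n)}$ is an initial segment of one of these names. There are $e^{o(n)}$ such segments. Hence Lemma~\ref{l:conc} applies to $N_n:=\{\phi^{(n)}\}$ for every $\ep>0$, and gives $\theta_\Sigma\le2\ep$.
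\end{proof}

We now obtain the zero entropy case, in a form which allows two different Bernoulli shifts, possibly of infinite entropy.

\begin{proposition}\label{p:zero}
Let $T$ and $S$ be aperiodic automorphisms of zero entropy and let $B$, $B'$ be Bernoulli shifts. If $T\times B\sim_\beta S\times B'$, then $T\sim_\beta S$.
\end{proposition}
\begin{proof}
Consider the associated shuffle. By Lemma~\ref{l:assoc}, it satisfies $\theta_\Sigma=0$. Its definition is symmetric in $T$ and $S$, and $h(T)=0$, so the same lemma gives $\theta_\Gamma=0$. The result follows from Theorem~\ref{t:crit}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Set $h:=h(T)=h(S)$, $Z:=T\times B$ and $Z':=S\times B$. These products have the same finite positive entropy, so by Abramov's formula $Z\sim_1Z'$. If $h=0$, we conclude by Proposition~\ref{p:zero}.

Assume that $h>0$. Identify $Z_A$ with $Z'_{A'}$, where $A$ and $A'$ have the same measure $a$. Passing to a subset of $A$ and to its image in $A'$, we may assume that the entropy of the probability vector $(a,1-a)$ is less than $h/4$. By Theorem~\ref{t:cited}(c), we can write $T\cong T'\times B_1$ and $S\cong S'\times B_2$, where $B_1$, $B_2$ are Bernoulli shifts and $h(T'),h(S')<h/4$.

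Taking traces on $A$ is an inclusion-preserving bijection from the factors of $Z$ which contain $A$ onto the factors of $Z_A$ for which the return time is measurable. It divides entropy by $a$. The same holds for $Z'$ and $A'$. Let $\mathcal F_1$ be the trace of the factor of $Z$ generated by $T'$ and $A$, and let $\mathcal F_2$ be the trace of the factor of $Z'$ generated by $S'$ and $A'$. Both are factors of $Z_A=Z'_{A'}$, and
\[
h(\mathcal F_1\vee\mathcal F_2)<h/a<h(Z_A).
\]
Choose a continuous path of finite partitions, with a bounded number of atoms, from the trivial partition to a generator of $Z_A$. The entropy of the factor generated by $\mathcal F_1\vee\mathcal F_2$ and the partition varies continuously along the path. So there is a factor $\mathcal F\supset\mathcal F_1\vee\mathcal F_2$ with $h(\mathcal F)=h/a$.

Let $R$ and $R'$ be the factors of $Z$ and $Z'$ with trace $\mathcal F$. They have entropy $h$, and $R\sim_1R'$. Now $R$ is a factor of $T'\times(B_1\times B)$ which contains the first coordinate. By Theorem~\ref{t:cited}(b), it is the product of $T'$ and a Bernoulli shift, whose entropy must be $h-h(T')=h(B_1)$. By Theorem~\ref{t:cited}(a), $R\cong T$. In the same way $R'\cong S$, and therefore $T\sim_1S$.
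\end{proof}

\section{Cancellation fails for different entropies}\label{s:J}

Both parts of Theorem~\ref{t:ex} come from one construction. The use of graphs of polynomials is borrowed from an example of Tsirelson in the theory of filtrations (see \cite{CL}), and the inductive estimate in Lemma~\ref{l:match} is in the spirit of \cite{Fe}.

Set
\[
q_0:=2^{11},\quad q_{k+1}:=q_k^{10},\quad h_0:=1,\quad h_{k+1}:=q_kh_k,\quad \mathcal A_k:=\mathbb F_{q_k}^2.
\]
Note that $h_k\le q_k$ and $\sum_k(\log q_k)/h_k<\infty$. Since $|\mathcal A_{k+1}|=q_k^{20}$, we may identify $\mathcal A_{k+1}$ with the set of polynomials over $\mathbb F_{q_k}$ of degree less than $20$. The graphs of two different polynomials are subsets of $\mathcal A_k$ with at most $19$ common points.

A \emph{$0$-block} is an element of $\mathcal A_0$, which is also its \emph{type}. A \emph{$(k+1)$-block of type $a\in\mathcal A_{k+1}$} is a sequence of $q_k$ $k$-blocks whose types list the points of the graph of $a$, each exactly once. So a $k$-block has $h_k$ positions and spells a word of length $h_k$ over $\mathcal A_0$. We define a \emph{random $k$-block} in two ways. In both, its type is uniformly distributed.
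\begin{itemize}
\item[(J)] At every level, each graph is listed according to a fixed ordering of the abscissas. A block is then determined by its type.
\item[(U)] At every level, the graphs are listed in uniformly random orders, independently for all the blocks involved.
\end{itemize}
In both cases, a uniformly chosen constituent of a random $(k+1)$-block is a random $k$-block. So the pairs consisting of a random $k$-block and a uniformly chosen position in it form a projective system of probability spaces. On its limit, moving the position one step to the right defines an aperiodic automorphism. We call it $J$ in the first case and $U$ in the second. We let $\gamma$ be the letter of $\mathcal A_0$ at the marked position.

\begin{lemma}\label{l:JU}
The automorphisms $J$ and $U$ are ergodic, $h(J)=0$ and $0<h(U)<\infty$.
\end{lemma}
\begin{proof}
Let $f$ be a bounded function of mean zero which depends only on the $k$-th pair, and let $K>k$. Choose two independent positions in a random $K$-block. With probability $1-1/q_{K-1}$, they lie in different constituents. The types of these constituents then have uniformly distributed distinct abscissas and independent uniform ordinates. So the two $(K-1)$-th pairs are independent up to an error $O(1/q_{K-1})$ in total variation. It follows that the average of $f$ over the positions of the $K$-block tends to $0$ in $L^2$. This averaging is an orthogonal projection which fixes the invariant functions. Hence these are orthogonal to every such $f$, which proves ergodicity.

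The sequence of the types of the $k$-blocks, together with their boundaries, is a factor of entropy at most $2(\log q_k)/h_k$. These factors generate, so $h(U)<\infty$. For $J$ they increase with $k$, so $h(J)=0$. Finally, the random orders inside the $1$-blocks give $h(U)\ge\log(q_0!)/q_0>0$.
\end{proof}

For $\tau\in\mathcal A_k^m$, let $N(\tau)$ be the set of words of length at least $\frac34mh_k$ which occur in some concatenation of $m$ $k$-blocks with the sequence of types $\tau$. For a point $z$ of either system, let $\tau_{k,m}(z)$ be the sequence of the types of $m$ consecutive $k$-blocks, starting from the one with the marked position. Then
\begin{equation}\label{e:name}
\begin{array}{c}
\text{every initial segment of the $\gamma$-name of $z$ whose length lies}\\
\text{between $\frac34mh_k$ and $(m-1)h_k$ belongs to $N(\tau_{k,m}(z))$.}
\end{array}
\end{equation}

\begin{lemma}\label{l:match}
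For every word $F$ and all $k$, $m$, there is $\tau_0\in\mathcal A_k^m$ such that
\[
d(F,N(\tau))\le mh_k/10\quad\Longrightarrow\quad\ell(\tau,\tau_0)\ge m/2\qquad(\tau\in\mathcal A_k^m).
\]
\end{lemma}
\begin{proof}
Let $\delta_0=e_0=0$, $\delta_{k+1}:=\delta_k+e_k/h_k$ and $e_{k+1}:=4e_k+19h_k$. By induction $e_{k+1}\le20h_k$, and so $\delta_k\le40/q_0<1/50$. We claim that if $u$ and $u'$ occur in two $k$-blocks of different types, then
\begin{equation}\label{e:ind}
\ell(u,u')\le\delta_k(|u|+|u'|)+e_k.
\end{equation}
This is clear for $k=0$. Assume it for some $k$. Let $u$ and $u'$ occur in concatenations of $p$ and $p'$ $k$-blocks, with sequences of types $\tau$ and $\tau'$, and fix a longest common subsequence of $u$ and $u'$. Join a block on one side to a block on the other side by an edge if some of their letters are matched. The edges do not cross, so there are at most $p+p'$ of them.

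The letters matched along different edges lie in disjoint subwords of $u$ and of $u'$. So we may sum \eqref{e:ind} over the edges which join blocks of different types. Among the remaining edges, any family without common endpoints gives a common subsequence of $\tau$ and $\tau'$. By K\"onig's theorem, these edges are covered by at most $\ell(\tau,\tau')$ blocks. Altogether,
\begin{equation}\label{e:star}
\ell(u,u')\le\delta_k(|u|+|u'|)+(p+p')e_k+h_k\,\ell(\tau,\tau').
\end{equation}
If $u$ and $u'$ occur in $(k+1)$-blocks of different types, we can take $p\le|u|/h_k+2$ and $p'\le|u'|/h_k+2$, and we have $\ell(\tau,\tau')\le19$. This gives \eqref{e:ind} for $k+1$. Thus \eqref{e:ind} and \eqref{e:star} hold for all $k$.

Now choose any $\tau_0$ with $d(F,N(\tau_0))\le mh_k/10$; if there is none, there is nothing to prove. If $\tau$ has the same property, there are $u\in N(\tau)$ and $u'\in N(\tau_0)$ with $d(u,u')\le mh_k/5$. Hence $\ell(u,u')\ge0.65\,mh_k$. On the other hand, \eqref{e:star} gives
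\[
\ell(u,u')\le2\delta_{k+1}mh_k+h_k\,\ell(\tau,\tau_0),
\]
and so $\ell(\tau,\tau_0)\ge m/2$.
\end{proof}

Zero entropy automorphisms which are not isomorphic to any proper tower over themselves already appear in \cite{ORW}. We need a property of this kind for $J$.

\begin{proposition}\label{p:J}
If $J\sim_\beta J$, then $\beta=1$.
\end{proposition}
\begin{proof}
The numbers $\beta$ with $J\sim_\beta J$ form a multiplicative group, so it is enough to exclude $\beta\ge18$. Let $(\phi,\pi)$ be the coding given by such an equivalence and by $\gamma$. By (W3), choose $\psi$ which depends only on the $k_0$-th pair and satisfies $\E\,d(\phi,\psi)\le1$. For $k\ge k_0$, set $n:=\lfloor18h_k/\beta\rfloor\le h_k$.

The word $\psi^{(n)}$ is determined by a position in a $k$-block and by the types of two $k$-blocks. So it takes at most $h_kq_k^4\le q_k^5$ values. Let $E_k$ be the set of points $z$ such that $d(F,N(\tau_{k,20}(z)))\le2h_k$ for one of these values $F$. With probability at least $1/2$, we have $d(\phi^{(n)},\psi^{(n)})\le2h_k$. In view of \eqref{e:length} and \eqref{e:name}, the set $\pi^{-1}E_k$ has measure at least $1/2-o(1)$ as $k\to\infty$.

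Except on a set of measure at most $20/q_k$, the twenty blocks defining $\tau_{k,20}$ lie in one $(k+1)$-block. Given their place in it, their ordinates are independent and uniform, as they are the values of a random polynomial of degree less than $20$ at twenty distinct points. A common subsequence of length $10$ with a fixed $\tau_0$ can be placed in at most $4^{20}$ ways, and each placement occurs with probability at most $q_k^{-10}$. By Lemma~\ref{l:match}, the measure of $E_k$ is at most
\[
20/q_k+q_k^5\cdot4^{20}q_k^{-10}\longrightarrow0.
\]
This contradicts \eqref{e:ac}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ex}(a)]
Let $A$ be the set of points whose position in the $1$-block is even. It has measure $1/2$ and constant return time $2$ under $J$. Set
\[
T:=J\times B,\qquad S:=J_A\times B\times B\times B.
\]
The second iterate of $B$ is isomorphic to $B\times B$. Hence the automorphism induced by $T\times B$ over $A$ is isomorphic to $S\times B$, and these two products are Kakutani equivalent.

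Suppose that $T\sim_\beta S$. Then $\beta=1/3$ by Abramov's formula, and Proposition~\ref{p:zero} gives $J\sim_{1/3}J_A$. We also have $J\sim_{1/2}J_A$. Thus $J\sim_{2/3}J$, which contradicts Proposition~\ref{p:J}.
\end{proof}

\section{An automorphism with no zero entropy part}\label{s:U}

We now turn to $U$. The types of its $k$-blocks carry little entropy, so in a product $T\times B$ they would be almost determined by $T$. We show that they are too random for this.

\begin{proof}[Proof of Theorem~\ref{t:ex}(b)]
We first note that for every $\tau_0\in\mathcal A_k^m$,
\begin{equation}\label{e:rare}
\text{the set }\{z:\ \ell(\tau_{k,m}(z),\tau_0)\ge m/2\}\text{ has measure at most }e^{-m}.
\end{equation}
Indeed, condition on the boundaries of all blocks and on the types of the blocks of levels above $k$. The orders inside the $(k+1)$-blocks remain independent and uniform. In one such block, $j$ prescribed places receive prescribed types with probability at most $(q_k-j)!/q_k!\le(e/q_k)^j$. A common subsequence of length $\lceil m/2\rceil$ can be placed in at most $4^m$ ways. So the measure in question is at most $4^m(e/q_k)^{m/2}\le e^{-m}$.

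Suppose that $T\times B\sim_\beta U$, where $h(T)=0$ and $B$ is a Bernoulli shift. Regard $T$ as a shift over a finite alphabet $\Sigma$, and let $(\phi,\pi)$ be the coding given by the equivalence and by $\gamma$. Apply Lemma~\ref{l:conc} with $\ep:=\beta/100$ to get $c>0$. Only then, fix $k$ so large that $3\beta(\log q_k)/h_k<c$.

For $n\ge1$, set $m:=\lceil1.1\,\beta n/h_k\rceil$. Let $N_n:=N(\tau_{k,m}\circ\pi)$ if this set contains $\phi^{(n)}$, and $N_n:=\{\phi^{(n)}\}$ otherwise. By \eqref{e:length} and \eqref{e:name}, the first case has probability tending to $1$. For large $n$, there are at most $q_k^{2m}\le e^{cn}$ sets of the form $N(\tau)$. So Lemma~\ref{l:conc} and Markov's inequality provide maps $F_n$ such that
\begin{equation}\label{e:last}
d\big(F_n(x^{(n)}),N(\tau_{k,m}\circ\pi)\big)\le6\ep n\le mh_k/10
\end{equation}
with probability at least $1/2-o(1)$.

Since $h(T)=0$, there is a set $\mathcal W_n\subset\Sigma^n$ of $e^{o(n)}$ words which contains $x^{(n)}$ with probability tending to $1$. Let $E_n$ be the set of points $z$ such that $d(F_n(a),N(\tau_{k,m}(z)))\le mh_k/10$ for some $a\in\mathcal W_n$. By \eqref{e:last}, the set $\pi^{-1}E_n$ has measure at least $1/2-o(1)$. By Lemma~\ref{l:match} and \eqref{e:rare}, the measure of $E_n$ is at most $e^{o(n)-m}$. This tends to $0$, because $m$ grows linearly with $n$. We obtain a contradiction with \eqref{e:ac}. In view of Lemma~\ref{l:JU}, the proof is complete.
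\end{proof}

\section{A remark on Pinsker factors}

Although the Pinsker factor is not preserved by inducing, the class of $T\times B$ contains no zero entropy factors beyond those already present in the class of $T$.

\begin{corollary}
Let $T$ be aperiodic and of finite entropy, and let $B$ be a Bernoulli shift. If $S$ is a zero entropy factor of an automorphism Kakutani equivalent to $T\times B$, then $S$ is a factor of an automorphism Kakutani equivalent to $T$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{l:assoc} and Theorem~\ref{t:crit}(a).
\end{proof}

Statement (i) of the introduction remains true when $B$ is replaced by any $K$-automorphism. Our proof of Proposition~\ref{p:zero} uses the concentration inequality \eqref{e:mcd}, and we do not know whether the proposition extends to $K$-automorphisms of finite entropy.

\end{document}
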